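\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}

\title{Subgroup conjugacy problem in 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be the fundamental group of a compact orientable $3$-manifold. We prove that one can decide whether a finitely generated subgroup of $G$ is conjugate to another one, and whether it is conjugate into it. We also show that the conjugacy problem is solvable for all graph manifolds in the sense of Frigerio, Lafont and Sisto of dimension $n$ if and only if $n\le 5$.
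\end{abstract}

\section{Introduction}

Let $M$ be a compact connected orientable $3$-manifold and let $G=\pi_1(M)$. A subgroup $H$ of $G$ is \emph{conjugate into} a subgroup $K$ if $gHg^{-1}\subset K$ for some $g\in G$. We study two decision problems.

\begin{problem}[Subgroup conjugacy problems]\label{pb}
Two subgroups $H$ and $K$ of $G$ are given by finite generating sets. Is $H$ conjugate to $K$? Is $H$ conjugate into $K$?
\end{problem}

The first question asks whether two covering spaces of $M$ are equivalent. The second asks whether a map to $M$, for instance an immersed surface, lifts to a given covering space.

The conjugacy problem for elements of $G$ was solved by J.-P. Pr\'eaux \cite{Pr}, and the membership problem by S. Friedl and H. Wilton \cite{FW}; see the survey \cite{AFW2}. For subgroups, the known approach is to distinguish conjugacy classes in finite quotients. This was done by F. Grunewald and D. Segal for virtually polycyclic groups \cite{GS}, by O. Bogopolski and K.-U. Bux for surface groups \cite{BB}, and by S. Chagas and P. Zalesskii for hyperbolic $3$-manifold groups \cite{CZ}. All these groups are subgroup separable. A closed irreducible $3$-manifold has a subgroup separable group only when it is geometric \cite{Su}, and to our knowledge Problem \ref{pb} was open for non-geometric manifolds.

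\begin{theorem}\label{main}
Let $G$ be the fundamental group of a compact orientable $3$-manifold. There is an algorithm which, given finitely generated subgroups $H$ and $K$ of $G$, decides whether $H$ is conjugate to $K$ and whether $H$ is conjugate into $K$. When the answer is positive, it returns a conjugating element.
\end{theorem}

Here is an outline of the proof. One reduces to the case where $M$ is closed. The spheres and tori which cut $M$ into geometric pieces then give an action of $G$ on a tree $\T$, with edge stabilizers trivial or isomorphic to $\Z^2$.

Suppose that $H$ contains a hyperbolic element, and let $e$ be an edge of its axis. If $gHg^{-1}\subset K$, then $ge$ lies in every $K$-invariant subtree. This leaves finitely many possibilities for the double coset $KgG_e$, so it is enough to look for a conjugator in the abelian group $G_e$. We find all such conjugators with the following result.

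\begin{theorem}\label{edgesintro}
Let $e$ and $e'$ be any two edges of $\T$, let $K$ be a finitely generated subgroup of $G$, and let $c\in G$. The set
$$\{(a,b)\in G_e\times G_{e'} \mid ab\in Kc\}$$
is definable in Presburger arithmetic, by a formula that can be computed.
\end{theorem}

Section \ref{prop} shows that, in any graph of groups with finitely generated free abelian edge groups, this statement passes from adjacent edges to arbitrary ones. Section \ref{nonell} applies it to non-elliptic subgroups. Section \ref{pieces} proves it for adjacent edges, and solves Problem \ref{pb} inside the vertex groups. Elliptic subgroups are treated in Section \ref{final}, using acylindricity.

The use of axes to reduce a conjugacy question to equations with unknown exponents appears in work of B. Beeker \cite{Be} on tuples of elements in graphs of free abelian groups. The analogue of Theorem \ref{edgesintro} for those groups and $K=\{1\}$ follows from \cite[Lemma 3.1]{Be}. To deal with a general $K$ we use the foldings of I. Kapovich, R. Weidmann and A. Myasnikov \cite{KWM}.

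In higher dimensions, elliptic elements become an obstruction. R. Frigerio, J.-F. Lafont and A. Sisto \cite{FLS} introduced graph manifolds of every dimension $n\ge3$, built from products of cusped hyperbolic manifolds and tori. Their work leaves open the conjugacy problem for these manifolds.

\begin{theorem}\label{high}
The fundamental group of a graph manifold of dimension $n\le5$ has solvable conjugacy problem. For every $n\ge 6$ there is a closed graph manifold of dimension $n$ whose fundamental group has unsolvable conjugacy problem.
\end{theorem}

This is proved in Section \ref{graph}. The closest earlier examples are the $\Z^4$-by-free groups of O. Bogopolski, A. Martino and E. Ventura \cite{BMV}.

Throughout the paper the ambient group is fixed and is not part of the input. Non-orientable $3$-manifolds are not covered by Theorem \ref{main}.

\section{Preliminaries}

\subsection{Conventions}

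\paragraph{Trees}
In Sections 2 to 4, $G$ is the fundamental group of a finite graph of finitely generated groups, with at least one edge and with free abelian edge groups. Its Bass--Serre tree \cite{Se} is $\T$, and $o$ is a base vertex. Edges are oriented, and $\bar e$ is the reverse of $e$. The stabilizer of a vertex or edge $x$ in a subgroup $K$ is written $K_x$. In algorithms, vertices and edges are given by coset representatives, and subgroups by finite generating sets.

A subgroup is \emph{elliptic} if it fixes a vertex. A finitely generated subgroup which is not elliptic contains a hyperbolic element, and the axis of this element lies in every invariant subtree.

A \emph{generating subtree} for $K=\langle k_1,\dots,k_r\rangle$ is a finite subtree $Y$ containing $o,k_1o,\dots,k_ro$. The union $KY$ is then a $K$-invariant subtree. An elliptic subgroup of $K$ fixes a vertex of $KY$, namely the projection of any of its fixed vertices. In particular, $K$ is elliptic if and only if it fixes a vertex of $Y$.

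\paragraph{Presburger sets}
A subset of $\Z^r$ is a \emph{Presburger set} if it is first-order definable in $(\Z,+,<)$. To \emph{compute} it is to give a defining formula. The same terms apply to subsets of any finitely generated free abelian group. These sets are effectively closed under Boolean operations and under images and preimages by affine maps, and their emptiness is decidable. If a computed set is known to be a subgroup, we can find generators: list its elements until they generate the whole set.

\subsection{Computing in the tree}

Our hypothesis on the vertex groups is the solvability of the next problem.

\begin{problem}[P1]
Given two edges $e,e'$ at a vertex $v$, possibly equal, a finitely generated subgroup $L\subset G_v$ and $c\in G_v$, compute
$$\{(a,b)\in G_e\times G_{e'}\mid ab\in Lc\}$$
as a Presburger set.
\end{problem}

Assume that (P1) is solvable. Setting $b=1$ gives $Lc\cap G_e$, which is empty or a coset of $L\cap G_e$. The case $L=\{1\}$ solves the word problem in $G_v$ and the membership problem for $G_e$. We can therefore put words of $G$ in reduced form. This allows us to construct the segment between two vertices of $\T$, to test whether an element fixes a vertex, and to test whether a finitely generated subgroup is elliptic.

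For vertices $w$ and $w'$, put $K(w,w')=\{k\in K\mid kw=w'\}$. This set is empty or a right coset of $K_{w'}$. The following lemma is a form of the folding algorithm of \cite{KWM}. We include the short proof.

\begin{lemma}\label{fold}
Assume that (P1) is solvable. Given a finitely generated subgroup $K$ and vertices $w,w'$, we can compute a finite generating set of $K_{w'}$, decide whether $K(w,w')$ is empty, and find one of its elements if it is not.
\end{lemma}

\begin{proof}
Take a generating subtree $Y$ containing $w$ and $w'$. We build a finitely generated groupoid $\K$ on the vertices of $Y$, with $\K(x,x')\subset K(x,x')$. At the start it is generated by the arrows $k_i\colon o\to k_io$. At every stage, a non-empty $\K(x,x')$ is a known coset of the group $\K(x',x')$, for which we know finitely many generators.

For edges $e,e'$ of $Y$ with origins $x,x'$, let
$$E(e,e')=\{k\in\K(x,x')\mid ke=e'\}.$$
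This set is empty or a coset of a subgroup of $G_{e'}$, and (P1) computes it. If $E(e,e')\not\subset E(\bar e,\bar e')$, add to $\K$ finitely many arrows between the endpoints of $e$ and $e'$ which generate the coset $E(e,e')$. This strictly enlarges $E(\bar e,\bar e')$. Edge groups satisfy the ascending chain condition, so after finitely many steps $E(e,e')=E(\bar e,\bar e')$ for all $e,e'$.

We claim that now $\K(w,w')=K(w,w')$. In $K\times Y$, identify $(k\gamma,y)$ with $(k,y')$ whenever $\gamma\in\K(y,y')$ for vertices, or $\gamma\in E(y,y')$ for edges. By the equalities just obtained, the quotient is a graph $X$. It is connected, since $(kk_i,o)$ is identified with $(k,k_io)$.

The map $X\to\T$ given by $(k,y)\mapsto ky$ is locally injective. Indeed, if edges $(k,e)$ and $(k',e')$ have the same origin in $X$ and the same image in $\T$, then $k'^{-1}k\in E(e,e')$. A locally injective map from a connected graph to a tree is injective. Hence $kw=w'$ forces $(k,w)$ and $(1,w')$ to be identified, which means that $k\in\K(w,w')$.
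\end{proof}

\section{Equations in edge stabilizers}\label{prop}

\begin{proposition}\label{edges}
Assume that (P1) is solvable. Given any two edges $e,e'$ of $\T$, a finitely generated subgroup $K$ of $G$ and $c\in G$, the set
$$S=\{(a,b)\in G_e\times G_{e'}\mid ab\in Kc\}$$
is a Presburger set, and we can compute it.
\end{proposition}

\begin{proof}
Let $e=e_0,e_1,\dots,e_m=e'$ be the successive edges of the smallest segment containing $e$ and $e'$. If this segment has a single edge, take $m=1$. Let $v_i$ be a common vertex of $e_i$ and $e_{i+1}$. Choose a generating subtree $Y$ for $K$ which contains $e$ and $ce'$.

Put $R_0=\{1\}$ and $R_m=\{c\}$. For $0<i<m$, let $R_i$ be a finite subset of $G$ such that $R_ie_i$ is the set of edges of $Y$ in the orbit of $e_i$. We claim that $(a,b)\in S$ if and only if there are $g_i\in R_i$ and $a_i\in G_{e_i}$ with $a_0=a$, $a_m=b^{-1}$ and
\begin{equation}\label{chain}
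Kg_ia_i=Kg_{i+1}a_{i+1}\qquad(0\le i<m).
\end{equation}

These equations imply $Ka=Kcb^{-1}$, so they are sufficient. Conversely, let $ab=kc$ with $k\in K$. The edges $ae=e$ and $ae'=abe'=kce'$ lie in the subtree $KY$, hence so does every $ae_i$. For $0<i<m$ this gives $a\in Kg_ia_i$ with $g_i\in R_i$ and $a_i\in G_{e_i}$. Every coset in \eqref{chain} is then equal to $Ka$. The claim follows.

Fix one of the finitely many choices of the $g_i$. Equation \eqref{chain} says that $g_ia_ia_{i+1}^{-1}g_{i+1}^{-1}$ belongs to $K$. This element sends $g_{i+1}v_i$ to $g_iv_i$, so the equation is equivalent to
$$a_ia_{i+1}^{-1}\in g_i^{-1}\,K(g_{i+1}v_i,g_iv_i)\,g_{i+1}.$$
The right-hand side is empty or a right coset of a finitely generated subgroup of $G_{v_i}$, and Lemma \ref{fold} computes it. By (P1), each equation is a computable Presburger condition on $(a_i,a_{i+1})$. We obtain $S$ by intersection, projection and finite union.
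\end{proof}

\begin{remark}\label{trivial}
When $K=\{1\}$, this proof uses (P1) only for $L=\{1\}$.
\end{remark}

\begin{corollary}\label{local}
Assume that (P1) is solvable. Given an edge $e$ and finitely generated subgroups $H,K$, we can compute $\{a\in G_e\mid aHa^{-1}\subset K\}$ as a Presburger set.
\end{corollary}

\begin{proof}
Let $h$ be a generator of $H$. The map $a\mapsto ha^{-1}h^{-1}$ is an isomorphism from $G_e$ to $G_{he}$, and
\begin{equation}\label{conj}
aha^{-1}\in K\iff a\,(ha^{-1}h^{-1})\in Kh^{-1}.
\end{equation}
Apply Proposition \ref{edges} to $e$ and $he$, and intersect over the generators.
\end{proof}

\section{Conjugacy problem for non-elliptic subgroups}\label{nonell}

\begin{theorem}\label{hyp}
Assume that (P1) is solvable. Given finitely generated subgroups $H$ and $K$, with $H$ not elliptic, we can decide both questions of Problem~\ref{pb}.
\end{theorem}

\begin{proof}
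Let $Y_H$ and $Y_K$ be generating subtrees. The axis of a hyperbolic element of $H$ lies in $HY_H$. After conjugating in $H$, we obtain a hyperbolic element $h\in H$ whose axis contains an edge $e$ of $Y_H$.

Suppose that $gHg^{-1}\subset K$. The edge $ge$ is on the axis of $ghg^{-1}\in K$, so it lies in $KY_K$. Multiplying $g$ on the left by an element of $K$ affects neither question. We may thus assume that $ge$ is an edge $e'$ of $Y_K$.

For each pair of edges $e$ of $Y_H$ and $e'$ of $Y_K$ in the same orbit, choose $g_0$ with $g_0e=e'$ and put $K_0=g_0^{-1}Kg_0$. It remains to examine the elements $g=g_0a$ with $a\in G_e$. We have $gHg^{-1}\subset K$ exactly when $aHa^{-1}\subset K_0$. Equality holds exactly when, in addition, $a^{-1}K_0a\subset H$. By Corollary \ref{local} both are computable Presburger conditions on $a$, so we can decide whether they can be satisfied.
\end{proof}

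\paragraph{Reduction of the elliptic case}
Let $H$ be elliptic. If it is conjugate to $K$, then $K$ is elliptic. Moreover, since elliptic subgroups of $K$ fix a vertex of $KY_K$, we have the following.

\begin{lemma}\label{red}
An elliptic subgroup is conjugate into $K$ if and only if it is conjugate into $K_w$ for some vertex $w$ of $Y_K$.\qed
\end{lemma}

The groups $K_w$ are computed by Lemma \ref{fold}. So, under (P1), Problem \ref{pb} reduces to pairs of elliptic subgroups. We note two consequences before returning to manifolds.

\begin{corollary}
Both questions of Problem \ref{pb} are decidable in the right-angled Artin group of a finite chordal graph. The first is decidable in every generalized Baumslag--Solitar group.
\end{corollary}

\begin{proof}
For free abelian vertex groups, (P1) is linear algebra. The group of a chordal graph is a tree of free abelian groups, the vertex groups being generated by the maximal cliques. Two elements of such vertex groups which have the same image in the abelianization are equal. For subgroups of the vertex groups, the two questions therefore become equality and inclusion.

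In a generalized Baumslag--Solitar group, elliptic subgroups are cyclic, and the conjugacy problem for elements is solvable \cite{Be}.
\end{proof}

\section{Algorithmic properties of geometric pieces}\label{pieces}

Let $M$ be closed and orientable. Cut it along the spheres of a prime decomposition. Then cut along its JSJ tori each aspherical summand which is not finitely covered by a torus bundle. This gives an action of $G=\pi_1(M)$ on a tree $\T$, possibly a point. An edge has trivial stabilizer, or has stabilizer $\Z^2$ and is called a \emph{torus edge}. By geometrization, each vertex group $\Gamma$ is of one of three types.
\begin{itemize}
\item \emph{Solvable type}: $\Gamma$ is virtually abelian, or is the group of a closed Nil or Sol manifold. Such a vertex meets a torus edge only if its piece is the twisted $I$-bundle over the Klein bottle, and then it meets exactly two.
\item \emph{Seifert type}: $\Gamma$ has an infinite cyclic normal subgroup $\langle f\rangle$, and $\Gamma/\langle f\rangle$ is the group of a hyperbolic $2$-orbifold whose singularities are cone points. The stabilizers of two distinct torus edges at the vertex intersect in $\langle f\rangle$. If the piece has boundary, $\Gamma$ is virtually $F\times\Z$ with $F$ free.
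\item \emph{Hyperbolic type}: $\Gamma$ is the group of a hyperbolic $3$-manifold of finite volume. The stabilizers of distinct edges at the vertex intersect trivially.
\end{itemize}
All these groups are finitely presented and subgroup separable, hence have solvable membership problem. We refer to \cite{AFW} for these facts. We also use the following results.
\begin{enumerate}
\item[(F1)] A group of hyperbolic type virtually embeds in a right-angled Artin group \cite{Ag2,Wi}.
\item[(F2)] A finitely generated subgroup of a group of hyperbolic type is geometrically finite, or contains with finite index the fibre group of a fibred finite cover \cite{Ag1,CG,Ca}. In the first case it is a retract of a subgroup of finite index \cite{Ag2,Wi,Ha,CDW}.
\item[(F3)] In a finitely generated group which virtually embeds in a right-angled Artin group, the solutions $(n_1,\dots,n_r)$ of an equation $g_0u_1^{n_1}g_1\cdots u_r^{n_r}g_r=1$ form a computable Presburger set \cite{LZ,FLZ}. The references use exponents in $\mathbb N$; splitting according to signs gives exponents in $\Z$.
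\item[(F4)] A group of hyperbolic type is biautomatic. In a biautomatic group, the normal forms of the elements conjugating $x$ to $y$ form a regular language, computable from $x$ and $y$ \cite[Sections 2.5 and 11.4]{Ep}.
\end{enumerate}

\subsection{Equations in a piece}

\begin{lemma}\label{retract}
Let $\Gamma$ be of hyperbolic type, or virtually $F\times\Z$ with $F$ free of finite rank. Given a finitely generated subgroup $K$, we can find a subgroup $\Gamma'$ of finite index and, writing $K'=K\cap\Gamma'$, one of the following:
\begin{itemize}
\item[(a)] a retraction $\rho\colon\Gamma'\to K'$, with $K'=K$ if $\Gamma$ is of hyperbolic type;
\item[(b)] an epimorphism $\chi\colon\Gamma'\to\Z$ with kernel $K'$.
\end{itemize}
\end{lemma}

\begin{proof}
For hyperbolic type, such data exist by (F2). In the other case, replace $K$ by its intersection with $F\times\Z$. By M. Hall's theorem, its projection $\bar K$ to $F$ is a free factor of a subgroup $F'$ of finite index. Choose a section $x\mapsto(x,\varphi(x))$ of $K\to\bar K$ and extend $\varphi$ to a homomorphism $F'\to\Z$. The automorphism $(x,m)\mapsto(x,m-\varphi(x))$ of $F'\times\Z$ takes $K$ to $\bar K\times d\Z$ for some $d\ge0$. This is a retract of $F'\times d\Z$ if $d>0$, and of $F'\times\Z$ if $d=0$.

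To find the data, enumerate the subgroups $\Gamma'$ of finite index, with their presentations and with generators of $K'$. A candidate for $\rho$ sends generators of $\Gamma'$ to words in the generators of $K'$, and is checked with the word problem. For (b), it is enough to find $\chi$ vanishing on $K'$ and $z$ with $\chi(z)=1$, such that $K'$ is normal in $\Gamma'$ and $\Gamma'=\langle K',z\rangle$. These conditions are checked with the membership problem.
\end{proof}

\begin{proposition}\label{piece}
Let $\Gamma$ be as in Lemma \ref{retract}. Given a finitely generated subgroup $K$, an element $c$, and free abelian subgroups $A,B$ with finite bases, we can compute $\{(a,b)\in A\times B\mid ab\in Kc\}$ as a Presburger set.
\end{proposition}

\begin{proof}
Let $N$ be the normal core of $\Gamma'$. Write $a=a'a_0$ and $b=b_0b'$, with $a'\in A\cap N$, $b'\in B\cap N$, and $a_0,b_0$ in finite transversals. Write $K$ as a finite union of cosets $kK'$. For fixed $a_0,b_0,k$, the condition $abc^{-1}\in kK'$ becomes
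$$x:=(k^{-1}a'k)\,w\,(cb'c^{-1})\in K',\qquad\text{where } w=k^{-1}a_0b_0c^{-1}.$$
The outer factors lie in $N$, so there is no solution unless $w\in\Gamma'$. Assume $w\in\Gamma'$.

In case (a) the condition is $\rho(x)x^{-1}=1$. In bases of $A\cap N$ and $B\cap N$, this is an equation as in (F3) together with linear relations between its exponents. In case (b) the condition is the affine equation $\chi(x)=0$.
\end{proof}

\begin{corollary}\label{P1}
Problem (P1) is solvable for the action of $\pi_1(M)$ on $\T$.
\end{corollary}

\begin{proof}
At a vertex which meets a torus edge, apply Proposition \ref{piece}; the Klein bottle group is covered by $F=\Z$. At any other vertex, (P1) is the membership problem.
\end{proof}

Together with Proposition \ref{edges}, this proves Theorem \ref{edgesintro}.

\subsection{Conjugacy in a piece}

\begin{proposition}\label{vertex}
Both questions of Problem \ref{pb} are decidable in each vertex group $\Gamma$.
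\end{proposition}

\begin{proof}
If $gHg^{-1}\subset H$, these two subgroups have the same image in every finite quotient of $\Gamma$, so they are equal by separability. Hence $H$ and $K$ are conjugate if and only if each is conjugate into the other. We only need to decide whether $H\neq\{1\}$ is conjugate into $K$.

\medskip\noindent\emph{Hyperbolic type.}
Apply Lemma \ref{retract} to $K$. Replacing $H$ in turn by finitely many conjugates, we may look for the conjugator $g$ in $\Gamma'$.

In case (b) we have $\Gamma'=K'\langle z\rangle$ with $\chi(z)=1$, so we may take $g\in\langle z\rangle$. Equivalence \eqref{conj} and Proposition \ref{piece} then decide the question.

In case (a) we have $K\subset\Gamma'$, so $H\subset\Gamma'$ is necessary. Assume it holds. If $gHg^{-1}\subset K$, then $ghg^{-1}=\rho(g)\rho(h)\rho(g)^{-1}$ for $h\in H$. Thus $u=\rho(g)^{-1}g$ lies in $\Gamma'$ and satisfies $uhu^{-1}=\rho(h)$ for every generator $h$ of $H$. Conversely, any such $u$ conjugates $H$ into $K$. By (F4), the normal forms of these elements $u$ form a computable regular language, since membership in $\Gamma'$ is a regular condition. We test it for emptiness.

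\medskip\noindent\emph{Seifert type.}
If $H\subset\langle f\rangle$, then $H$ is normal and we test whether $H\subset K$. Otherwise choose $h\in H$ with non-trivial image $\bar h$ in $Q=\Gamma/\langle f\rangle$.

Fix a faithful convex cocompact action of $Q$ on $\mathbb H^2$ and a point $p\in\mathbb H^2$. The image $\bar K$ of $K$ is quasiconvex in $Q$, and a quasiconvexity constant can be computed \cite{Ka}. We thus obtain $R$ such that the closed convex hull $C$ of $\bar Kp$ lies within distance $R$ of $\bar Kp$.

As $Q$ has no reflections, $\bar h$ has an axis or a unique fixed point; call this set $X$. It lies in every non-empty closed convex set invariant under $\bar h$. Translation lengths and rotation angles in $Q$ are bounded below, so $d(p,X)\le d(p,\bar hp)+c_0$ for a constant $c_0$ depending only on the action. If $ghg^{-1}\in K$, then $\bar gX\subset C$, and hence
$$d(\bar gp,\bar Kp)\le R+d(p,\bar hp)+c_0 .$$
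It follows that $g\in K\langle f\rangle s$, with $s$ in a computable finite set.

Replacing $H$ by $sHs^{-1}$, we must decide whether $f^nHf^{-n}\subset K$ for some $n$. Let $H_0$ be the centralizer of $f$ in $H$, which has index at most $2$. The condition $H_0\subset K$ is necessary, and it is sufficient if $H_0=H$. Otherwise take $t\in H\setminus H_0$. Since $f^ntf^{-n}=f^{2n}t$, the only further condition is $t\in\langle f^2\rangle K$. These are instances of the membership problem.

\medskip\noindent\emph{Solvable type.}
In virtually polycyclic groups, presentations of subgroups and intersections are computable, and the conjugacy problem is solvable \cite{BCRS}.

Suppose first that $\Gamma$ has a normal free abelian subgroup $A$ of finite index. As above, we may look for the conjugator in $A$. Then \eqref{conj} asks that the image of $a$ under an endomorphism of $A$ lie in $A\cap Kh^{-1}$, which is empty or a coset. This is linear algebra, and the procedure is uniform in $\Gamma$.

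The same procedure applies in a Nil or Sol group whenever $K$ contains a normal subgroup $N$ with $\Gamma/N$ virtually abelian, as the question can be asked in $\Gamma/N$. We show that in the remaining cases $K=\langle k\rangle$ is cyclic, and that for $k\ne1$ an element $h$ can be conjugate to $k^m$ for at most one value of $|m|$, which is computable. Then $H$ must be cyclic, and the conjugacy problem settles the question. Recall that a torsion-free virtually cyclic group is cyclic.

A Nil group has a normal subgroup $\langle f\rangle$ whose quotient is a plane crystallographic group. If $K\cap\langle f\rangle\ne\{1\}$, take this intersection as $N$. Otherwise $K$ embeds in the quotient. Its image has infinite index because $\Gamma$ is not virtually abelian, so $K$ is cyclic. Comparing the Euclidean translation lengths of $h$ and $k$ gives $|m|$.

A Sol group has a normal subgroup $A\simeq\Z^2$ whose quotient is infinite cyclic or infinite dihedral. The generating translation of the quotient acts on $A$ by a hyperbolic matrix $\phi$. If $K\cap A$ has rank $2$, take for $N$ a subgroup $dA\subset K$ with $d>0$. If it has rank $1$, then $K$ has finite image in $\Gamma/A$, since no non-zero power of $\phi$ preserves a rational line. If it has rank $0$, then $K$ embeds in $\Gamma/A$. In the last two cases $K$ is cyclic.

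If $k$ has infinite order in $\Gamma/A$, translation lengths in this quotient give $|m|$. Otherwise $k^2\in A$, and $h^2\in A$ is necessary. The quadratic form $q(x)=\det(x,\phi x)$ on $A$ vanishes only at $0$ and is preserved by $\Gamma$ up to sign. Hence $m^2|q(k^2)|=|q(h^2)|$.
\end{proof}

\section{Subgroup conjugacy problem}\label{final}

We keep the notation of Section \ref{pieces}. A non-trivial element of $G$ can only fix torus edges. The JSJ trees of the summands that were cut are $4$-acylindrical \cite[Lemma 2.4]{WZ}. Thus the fixed subtree $\mathrm{Fix}(H)$ of a non-trivial subgroup $H$ has diameter at most $4$, although it may be infinite. Let $N(H)$ denote the normalizer of $H$ in $G$.

\begin{lemma}\label{fix}
Given a finitely generated elliptic subgroup $H\ne\{1\}$, we can compute a finite set $V_H$ of vertices of $\mathrm{Fix}(H)$ which meets every $N(H)$-orbit of vertices of $\mathrm{Fix}(H)$.
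\end{lemma}

\begin{proof}
Let $v$ be a vertex fixed by $H$. We first compute a finite set $E_v$ of edges of $\mathrm{Fix}(H)$ at $v$ which meets every orbit of such edges under $N(H)\cap G_v$.
\begin{itemize}
\item If $v$ is of solvable type, there are at most two torus edges to test.
\item If $v$ is of Seifert type and $H\subset\langle f\rangle$, then $G_v$ normalizes $H$. Take one torus edge from each $G_v$-orbit.
\item In the other cases $H$ fixes at most one edge at $v$. Proposition \ref{vertex}, applied to $H$ and the incident edge groups, tells us whether there is one. If so, we find it by enumeration.
\end{itemize}
Start from one fixed vertex $v_0$. Let $V_H$ be the set of vertices reached in at most four steps, where a step from $v$ follows an edge of $E_v$.

Any fixed vertex $w$ is joined to $v_0$ by a path of length at most $4$ in $\mathrm{Fix}(H)$. An element of $N(H)\cap G_{v_0}$ moves the first edge of this path into $E_{v_0}$. Repeating this with the rest of the translated path moves $w$ into $V_H$.
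\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ has boundary, its double is closed and orientable, and its group $G'$ has a retraction $r$ onto $G$. If $g\in G'$ and $gHg^{-1}\subset K$, then $r(g)Hr(g)^{-1}=gHg^{-1}$. Both questions therefore have the same answers in $G$ and $G'$, and we may assume that $M$ is closed.

If $\T$ is a point, apply Proposition \ref{vertex}. Otherwise (P1) is solvable by Corollary \ref{P1}, and we can test whether $H$ is elliptic. If it is not, apply Theorem \ref{hyp}. The case $H=\{1\}$ is immediate.

Let $H$ be elliptic and non-trivial. By Lemma \ref{red} and the remark preceding it, we may assume that $K$ fixes a known vertex $w$. If $gHg^{-1}\subset K$, then $g^{-1}w\in\mathrm{Fix}(H)$. Multiplying $g$ on the right by an element of $N(H)$, we may assume that $g^{-1}w\in V_H$. For each $v\in V_H$ in the orbit of $w$, choose $g_v$ with $g_vv=w$. Then $H$ is conjugate to (respectively into) $K$ if and only if one of the subgroups $g_vHg_v^{-1}$ is conjugate to (respectively into) $K$ within $G_w$. Proposition \ref{vertex} decides this.

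When a conjugator exists, we find one by enumerating $G$, since the membership problem is solvable in $G$ \cite{FW}.
\end{proof}

\section{Case of higher-dimensional graph manifolds}\label{graph}

We recall the definition from \cite{FLS}. A \emph{piece} of dimension $n$ is a product $N\times T^d$, where $N$ is a non-compact finite-volume hyperbolic manifold of dimension $n-d\ge3$ with toric cusps, truncated along those cusps. A \emph{graph manifold} is a connected manifold obtained from finitely many pieces by gluing pairs of boundary tori with affine diffeomorphisms.

Its fundamental group $G$ is a graph of groups with vertex groups $\Lambda_v\times F_v$, where $\Lambda_v=\pi_1(N)$ and the \emph{fibre} $F_v$ is $\Z^d$. An edge group $A_e\simeq\Z^{n-1}$ is the product of a cusp subgroup and the fibre. The stabilizers of two distinct edges at a vertex of the Bass--Serre tree intersect in the fibre.

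The group $\Lambda_v$ is torsion-free and hyperbolic relative to abelian subgroups, so its existential theory with constants is decidable \cite{Da}. A cusp subgroup is the centralizer of any of its non-trivial elements. In $\Lambda_v$ we can therefore decide conjugacy, conjugacy of an element into a cusp subgroup, and membership in a product of two cusp subgroups.

An edge $e$ from $v$ to $w$ gives embeddings of $F_v$ and $F_w$ as direct summands of $A_e$. Their intersection defines an isomorphism $\psi_e$ from a direct summand of $F_v$ to a direct summand of $F_w$. Let $\sim$ be the equivalence relation on $\bigsqcup_vF_v$ generated by $x\sim\psi_e(x)$.

\begin{lemma}\label{fibres}
Two elements of the fibres are conjugate in $G$ if and only if they are equivalent under $\sim$. If $\sim$ is decidable, then $G$ has solvable conjugacy problem.
\end{lemma}

\begin{proof}
Since edge groups are abelian, an element which fixes an edge of the tree above $e$ determines an element of $A_e$, by conjugating that edge to the standard lift of $e$. If it fixes two distinct edges at a vertex, it lies in the fibre, which is central in the vertex group. The two elements it determines are then images of the same element of $F_v$. Fixed sets are connected, so conjugacy between elements of the groups $A_e$ and $F_v$ is the equivalence relation generated by the embeddings $F_v\to A_e$. This proves the first statement. It also reduces conjugacy of elements fixing an edge to the relation $\sim$.

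We can recognize the elliptic elements which fix no edge. Such an element fixes a unique vertex, so conjugacy between them is decided in a vertex group.

Finally, let $h$ and $h'$ be hyperbolic. Problem (P1) is solvable for $L=\{1\}$: we can decide whether $ab=c$ has a solution, and the solutions then form a coset of $\{(x,x^{-1})\mid x\in G_e\cap G_{e'}\}$. As in Theorem \ref{hyp}, after multiplication by a power of $h'$, a conjugator lies in one of finitely many computable cosets $g_0G_e$. The condition on $a\in G_e$ is
$$a\,(ha^{-1}h^{-1})=g_0^{-1}h'g_0h^{-1}.$$
Proposition \ref{edges} and Remark \ref{trivial} decide whether it has a solution.
\end{proof}

\begin{proposition}
If $n\le5$, the relation $\sim$ is decidable.
\end{proposition}

\begin{proof}
Every fibre has rank at most $2$. The $\psi_e$ are isomorphisms between direct summands. They therefore preserve the greatest common divisor of the coordinates, and $mx\sim my$ is equivalent to $x\sim y$ for $m\ge1$. It suffices to compare two primitive vectors $x$ and $y$.

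Let $\approx$ be the equivalence relation generated by the $\psi_e$ of rank $2$. These are isomorphisms between whole fibres. Transporting along a maximal forest of the corresponding subgraph reduces $\approx$ to the orbit problem for finitely generated subgroups of $GL_2(\Z)$ acting on $\Z^2$. That problem is decidable \cite{BMV}.

Let $S$ be the finite set consisting of $x$, $y$, and all generators of the domains and ranges of the $\psi_e$ of rank $1$. In a chain from $x$ to $y$, each step of rank $1$ joins two elements of $S$. So $x\sim y$ if and only if $x$ and $y$ are connected in the finite graph on $S$ whose edges are given by $\approx$ and by the steps of rank $1$.
\end{proof}

In rank $3$ the domain of $\psi_e$ can be a plane, and this is enough to test a coordinate.

\begin{proposition}
For every $n\ge6$, there is a closed graph manifold of dimension $n$ for which $\sim$ is undecidable.
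\end{proposition}

\begin{proof}
Taking a product with a torus, we may assume $n=6$.

By \cite{Mi}, there is a deterministic two-counter machine whose halting problem is undecidable. We may assume that it empties its counters before entering its halting state $q_h$. Following Minsky, encode the counters $(i,j)$ by $x=2^i3^j$. An instruction either multiplies $x$ by a prime $p\in\{2,3\}$, or branches according to whether $p$ divides $x$, dividing by $p$ when it does. The machine is thus described by finitely many \emph{rules}
$$(q,\;r+mt)\longrightarrow(q',\;r'+m't)\qquad(t\in\Z),$$
where $q,q'$ are states and $m,m'>0$. Every pair $(q,x)$ has at most one successor, and $(q_h,1)$ has none. The pairs leading to $(q_h,1)$ therefore form one class of the equivalence relation generated by the rules. This class is not recursive.

Take a graph with one vertex for each state and one for each rule, all with fibre $\Z^3$. For a rule $\sigma$ as above, add three edges carrying the following maps:
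$$\begin{array}{ll}
\text{from $q$ to $\sigma$:}& (x,0,z)\mapsto(x,0,z),\\
\text{from $\sigma$ to $\sigma$:}& (x,y,z)\mapsto(x-mz,\;y+m'z,\;z),\\
\text{from $\sigma$ to $q'$:}& (rz,y,z)\mapsto(y+r'z,\;0,\;z).
\end{array}$$
Each is an isomorphism between direct summands and preserves $z$. Represent $(q,x)$ by $(x,0,1)\in F_q$.

In the plane $z=1$ of $F_\sigma$, an orbit of the second map meets each of the lines $y=0$ and $x=r$ at most once. It meets both exactly when it contains $(r+mt,0,1)$ and $(r,m't,1)$ for some $t$. The third map sends the latter vector to $(r'+m't,0,1)$. Hence $\sim$ induces on the pairs $(q,x)$ exactly the equivalence relation generated by the rules, and is undecidable. This remains true if we keep only the component of the graph containing $q_h$.

It remains to realize these maps by a manifold. For a vertex of valence $k$, take the piece $N\times T^3$, where $N$ is the exterior of a hyperbolic link with $k$ components. Assign its boundary tori to the incident ends of edges. For each edge we need an isomorphism $\Phi\colon C\oplus F\to C'\oplus F'$, where $F,F'$ are the fibres, and $C=\langle c_1,c_2\rangle$ and $C'=\langle c_1',c_2'\rangle$ are the cusp groups.

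If the prescribed map $\psi$ has rank $3$, extend it by $c_i\mapsto c_i'$. If $\psi\colon D\to D'$ has rank $2$, write $F=D\oplus\langle u\rangle$ and $F'=D'\oplus\langle u'\rangle$, and extend it by
$$u\mapsto c_1',\qquad c_1\mapsto u',\qquad c_2\mapsto c_2'.$$
In both cases $F\cap\Phi^{-1}(F')$ is the domain of $\psi$. Gluing by affine diffeomorphisms which induce the maps $\Phi$ gives a closed graph manifold with the prescribed $\psi_e$.
\end{proof}

Theorem \ref{high} follows from Lemma \ref{fibres} and these two propositions.

\begin{thebibliography}{99}

\bibitem{Ag1} I. Agol. Tameness of hyperbolic 3-manifolds. arXiv:math/0405568.

\bibitem{Ag2} I. Agol. The virtual Haken conjecture. With an appendix by I. Agol, D. Groves and J. Manning. \emph{Doc. Math.} 18, 2013.

\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton. \emph{3-manifold groups}. EMS Series of Lectures in Mathematics, 2015.

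\bibitem{AFW2} M. Aschenbrenner, S. Friedl and H. Wilton. Decision problems for 3-manifolds and their fundamental groups. \emph{Geom. Topol. Monogr.} 19, 2015.

\bibitem{BCRS} G. Baumslag, F. Cannonito, D. Robinson and D. Segal. The algorithmic theory of polycyclic-by-finite groups. \emph{J. Algebra} 142, 1991.

\bibitem{Be} B. Beeker. Multiple conjugacy problem in graphs of free abelian groups. arXiv preprint, 2011.

\bibitem{BB} O. Bogopolski and K.-U. Bux. Subgroup conjugacy separability for surface groups. arXiv preprint, 2014.

\bibitem{BMV} O. Bogopolski, A. Martino and E. Ventura. Orbit decidability and the conjugacy problem for some extensions of groups. \emph{Trans. Amer. Math. Soc.} 362, 2010.

\bibitem{CG} D. Calegari and D. Gabai. Shrinkwrapping and the taming of hyperbolic 3-manifolds. \emph{J. Amer. Math. Soc.} 19, 2006.

\bibitem{Ca} R. Canary. A covering theorem for hyperbolic 3-manifolds and its applications. \emph{Topology} 35, 1996.

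\bibitem{CZ} S. Chagas and P. Zalesskii. Hyperbolic 3-manifold groups are subgroup conjugacy separable. arXiv preprint, 2016.

\bibitem{CDW} E. Chesebro, J. DeBlois and H. Wilton. Some virtually special hyperbolic 3-manifold groups. \emph{Comment. Math. Helv.} 87, 2012.

\bibitem{Da} F. Dahmani. Existential questions in (relatively) hyperbolic groups. \emph{Israel J. Math.} 173, 2009.

\bibitem{Ep} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston. \emph{Word processing in groups}. Jones and Bartlett, 1992.

\bibitem{FLZ} M. Figelius, M. Lohrey and G. Zetzsche. Closure properties of knapsack semilinear groups. \emph{J. Algebra} 589, 2022.

\bibitem{FW} S. Friedl and H. Wilton. The membership problem for 3-manifold groups is solvable. \emph{Algebr. Geom. Topol.} 16, 2016.

\bibitem{FLS} R. Frigerio, J.-F. Lafont and A. Sisto. Rigidity of high dimensional graph manifolds. \emph{Ast\'erisque} 372, 2015.

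\bibitem{GS} F. Grunewald and D. Segal. Conjugacy in polycyclic groups. \emph{Comm. Algebra} 6, 1978.

\bibitem{Ha} F. Haglund. Finite index subgroups of graph products. \emph{Geom. Dedicata} 135, 2008.

\bibitem{Ka} I. Kapovich. Detecting quasiconvexity: algorithmic aspects. In \emph{Geometric and computational perspectives on infinite groups}, DIMACS Series 25, 1996.

\bibitem{KWM} I. Kapovich, R. Weidmann and A. Myasnikov. Foldings, graphs of groups and the membership problem. \emph{Internat. J. Algebra Comput.} 15, 2005.

\bibitem{LZ} M. Lohrey and G. Zetzsche. Knapsack in graph groups. \emph{Theory Comput. Syst.} 62, 2018.

\bibitem{Mi} M. Minsky. \emph{Computation: finite and infinite machines}. Prentice-Hall, 1967.

\bibitem{Pr} J.-P. Pr\'eaux. Conjugacy problem in groups of oriented geometrizable 3-manifolds. \emph{Topology} 45, 2006.

\bibitem{Se} J.-P. Serre. \emph{Trees}. Springer, 1980.

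\bibitem{Su} H. Sun. Non-LERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups. \emph{Duke Math. J.} 168, 2019.

\bibitem{WZ} H. Wilton and P. Zalesskii. Profinite properties of graph manifolds. \emph{Geom. Dedicata} 147, 2010.

\bibitem{Wi} D. Wise. \emph{The structure of groups with a quasiconvex hierarchy}. Annals of Mathematics Studies 209, 2021.

\end{thebibliography}
\end{document}
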